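\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\nm}[2]{\| #1 \|_{#2}}
\newcommand{\sn}[1]{| #1 |_{y}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]

\begin{document}

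\title{Global well-posedness for Schr\"odinger maps\\ of small energy on a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger map flow from the strip $\R\times(0,\pi)$ into a compact K\"ahler manifold under the Neumann boundary condition. For the sphere, this is the Landau-Lifshitz equation without damping. We show that smooth solutions of small energy exist for all time, and that their flow extends continuously to all data of small energy. The same is true under a constant Dirichlet condition when the target is Hermitian symmetric. The main step is an $L^4$ Strichartz estimate, with no loss of derivatives, for the covariant Schr\"odinger operator along the solution.
\end{abstract}

\section{Introduction}\label{S1}

Let $N$ be a compact connected K\"ahler manifold of complex dimension $n$ with complex structure $J$, and let $\Sigma=\R\times(0,\pi)$, with coordinates $(x,y)$. This paper concerns the Schr\"odinger map equation
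\begin{equation}\label{sm}
\left\{
\begin{aligned}
\pa_t u&=J(u)\tau(u)\quad\text{on }\R\times\Sigma,\\
u(0)&=u_0,
\end{aligned}
\right.
\end{equation}
for a map $u$ with values in $N$, where $\tau(u)$ is the tension field. We impose one of the boundary conditions
\[
\text{(N)}\quad \pa_yu=0\ \text{ on }\pa\Sigma,
\qquad\qquad
\text{(D)}\quad u=Q\ \text{ on }\pa\Sigma .
\]
In case (N) the target is arbitrary. In case (D) we assume that $N$ has a holomorphic isometry $\iota$ with $\iota(Q)=Q$ and $d\iota_Q=-\mathrm{id}$. This holds at every point $Q$ of a Hermitian symmetric space.

When $N=\mathbb S^2$, (\ref{sm}) is the Landau-Lifshitz equation $\pa_tu=u\times\Delta u$. It describes the magnetization of a ferromagnetic ribbon driven by the exchange interaction, and (N) is the natural condition at a free edge.\bigskip

Smooth solutions conserve the energy
\[
E(u):=\frac12\int_\Sigma|\nabla u|^2\,dxdy .
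\]
In two dimensions $E$ is invariant under dilations, so the problem is energy critical. Solutions of large energy on $\R^2$ can blow up \cite{MRR,P}, and the basic question is whether smallness of the energy prevents singularities.\bigskip

Smooth local solutions on $\R^d$ and on closed manifolds were constructed in \cite{SSB,DW}. In one dimension they are global \cite{CSU,RRS,WZ}. On $\R^2$, global regularity for small energy is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT} for the sphere, and to Li \cite{L} for compact K\"ahler targets (see also \cite{DM}). The proofs on $\R^2$ compensate the derivative in the nonlinearity by local smoothing or bilinear estimates, which express that fast waves leave a bounded region quickly in every direction. On a strip this is false for the waves which bounce between the two sides.

Much less is known for domains with a boundary or a periodic direction. Chen and Wang \cite{CW1,CW2,CW3} proved local well-posedness of the Neumann problem for $N=\mathbb S^2$ on bounded domains, in $H^3$ and above, and global existence in one dimension. In \cite{CW3} even the local existence for general K\"ahler targets is posed as a problem. On $\T^d$, Tu and Zhou \cite{TZ} proved local well-posedness in $H^s$ for $s>d/2+5/6$. As far as we know, global regularity for small energy has been open on the strip, also for $N=\mathbb S^2$, and on every other surface with trapped rays. We prove it here for the strip.\bigskip

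Set $\iota=\mathrm{id}$ in case (N). In both cases $\iota^2=\mathrm{id}$. We embed $N$ isometrically in a Euclidean space so that $\iota$ is the restriction of an orthogonal map; for any isometric embedding $j$, the embedding $(j,j\circ\iota)/\sqrt2$ has this property. We extend maps on $\Sigma$ to the cylinder $Z:=\R\times\T$, $\T:=\R/2\pi\mathbb Z$, by
\begin{equation}\label{sym}
u(x,-y)=\iota(u(x,y)),
\end{equation}
and all norms are taken on $Z$. Let $\cE^1$ be the set of all maps $\Sigma\to N$ of finite energy, with trace $Q$ in case (D), and put
\[
\cE^k:=\{u\in\cE^1:\nabla u\in H^{k-1}(Z)\},\qquad \cE^\infty:=\bigcap_k\cE^k .
\]
Thus $\cE^2$ consists of the maps with $\nabla u\in H^1(\Sigma)$ which satisfy the boundary condition. For larger $k$ the definition also contains compatibility conditions. Our first result is global regularity.

\begin{thm}\label{T1}
There are constants $\ep_0,C>0$ such that the following holds for every $u_0\in\cE^\infty$ with $E(u_0)<\ep_0^2$.\\
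(i) (Existence and uniqueness) The problem (\ref{sm}) has a unique global smooth solution $u(t)\in\cE^\infty$ with $\nabla u\in L^\infty_{\rm loc}(\R;H^k)$ for all $k$.\\
(ii) (Bounds) For all $t\in\R$,
\[
\nm{\nabla u}{L^4([t,t+1]\times Z)}\le CE(u_0)^{1/2},
\qquad
\nm{\nabla u(t)}{H^1}\le Ce^{C|t|}\nm{\nabla u_0}{H^1}.
\]
\end{thm}

The second result is well-posedness at the critical regularity. We say that $u_j\to u$ in $\cE^1$ if $u_j-u\to0$ in $H^1$.

\begin{thm}\label{T2}
Let $\mathcal B:=\{u_0\in\cE^1:E(u_0)<\ep_0^2\}$.\\
(a) (Continuity) The map $(t,u_0)\mapsto u(t)$ of Theorem \ref{T1} has a unique continuous extension $\R\times\mathcal B\to\mathcal B$. The extension is a flow, and its orbits are weak solutions of (\ref{sm}) with constant energy.\\
(b) (Difference estimate) If $u_0,\tilde u_0\in\mathcal B$ and $\nm{u_0-\tilde u_0}{L^2}<\ep_0$, then
\begin{equation}\label{lip}
\nm{u(t)-\tilde u(t)}{L^2}\le Ce^{C|t|}\nm{u_0-\tilde u_0}{L^2}.
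\end{equation}
(c) (Regularity) If $u_0\in\mathcal B\cap\cE^k$ for an integer $k\ge2$, then $\nabla u\in L^\infty_{\rm loc}(\R;H^{k-1})$.
\end{thm}

\begin{rmk}
(i) Only the energy is assumed to be small. In case (N) the data need not have limits as $x\to\pm\infty$.\\
(ii) By scaling, the same $\ep_0$ gives global existence on strips of every width. In particular, data whose energy per unit width is at most $\Lambda$ have global solutions on all strips of width less than $\ep_0^2/\Lambda$, however large $\Lambda$ is.\\
(iii) The solutions of Theorem \ref{T2} are unique as limits of smooth solutions. We do not claim uniqueness among all weak solutions.
\end{rmk}

Let us outline the proof. Covariant derivatives of $u$, and differences of nearby solutions, satisfy equations $(D_t-JD_kD_k)f=G$, where $D$ is the pull-back connection. We keep all first order terms inside this magnetic operator, so that $G$ loses no derivative. The theorems then follow from one gauge invariant estimate (Proposition \ref{Pkey}): the $L^4$ inequality of Takaoka and Tzvetkov \cite{TT} for the free equation on $Z$ remains true for the magnetic operator.

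To prove this we use an orthonormal frame, as in \cite{CSU}, and choose it parallel across the strip. No term containing $\pa_yf$ then remains, so no smoothing is needed in the trapped direction. The terms containing $\pa_x$ combine, by the K\"ahler symmetries of the curvature, into expressions of the form
\begin{equation}\label{null}
\psi(x,y')\,\pa_x\big(\overline{\psi(x,y')}f(x,y)\big),\qquad \psi=\nabla u,
\end{equation}
integrated in $y'$ against bounded kernels. For free waves, (\ref{null}) is controlled by the one-dimensional bilinear identity of Ozawa and Tsutsumi \cite{OT}, with nothing to spare.

We therefore need a function space in which this bilinear estimate holds without logarithmic loss, and whose dual norm controls the Duhamel integral. We obtain one by adding to $V^2_\Delta$ \cite{HHK} a family of smoothing norms defined by Lipschitz curves. Bejenaru \cite{B} recently constructed a space with these two properties for dyadic frequency blocks in $\R^d$, $d\ge2$, also by adding smoothing norms to $V^2_\Delta$. Our space is one-dimensional, vector valued and Galilean invariant, and its construction is different. The monotonicity behind it is of the same kind as Glimm's interaction functional \cite{G} and the bilinear virial estimates of \cite{PV,IT}.

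For Theorem \ref{T2} we compare two solutions along a path of data, following \cite{BIKT}. The path is made of the approximation of Schoen and Uhlenbeck \cite{SU} and of a segment projected onto the target, as in \cite{Sh}.\bigskip

Section \ref{S2} contains the local theory, and Section \ref{S3} the function spaces. The frame and the structure (\ref{null}) are obtained in Section \ref{S4}. Theorem \ref{T1} is proved in Section \ref{S5}, and Theorem \ref{T2} in Section \ref{S6}. We only discuss $t\ge0$, since reversing time amounts to replacing $J$ by $-J$.\bigskip

We close with some notation. The indices $0,1,2$ refer to $t,x,y$. Repeated indices $j,k$ of $D$ and $\psi$ are summed over $1,2$. We write $a\lesssim b$, or $a=O(b)$, if $|a|\le Cb$ with $C$ depending only on the target and on the order of differentiation. For a function $f$ of $(t,x,y)$ we set
\[
\sn{f}(t,x):=\nm{f(t,x,\cdot)}{L^2(\T)},\qquad \av f:=\frac1{2\pi}\int_\T f\,dy .
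\]
The inner product of $L^2(Z)$ is $\ip{\cdot}{\cdot}$, and $L:=\pa_t-i\Delta$. In Sections \ref{S3}--\ref{S5}, frequencies, convolutions, the $\dot H^{1/2}$ norm and the Hardy-Littlewood maximal operator $\cM$ refer to the variable $x$ alone, and $\iint$ means integration in $(t,x)$.

\section{Existence and uniqueness of smooth solutions}\label{S2}

By a \textit{smooth solution} we mean a smooth solution of (\ref{sm}) on $Z$ such that $\nabla u$ is bounded in every $H^k$, locally in time. Let $D$ be the connection of $u^*TN$, let $R$ be the curvature tensor of $N$, and put $\psi_\alpha:=\pa_\alpha u$, $\psi:=(\psi_1,\psi_2)$. Then
\begin{equation}\label{comp}
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad [D_\alpha,D_\beta]=R(\psi_\alpha,\psi_\beta),\qquad \psi_0=JD_k\psi_k .
\end{equation}
With $\cL:=D_0-JD_kD_k$, these identities give
\begin{equation}\label{msm}
\cL\psi_j=JR(\psi_j,\psi_k)\psi_k .
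\end{equation}
Commuting further spatial derivatives, we get by induction
\begin{equation}\label{high}
|\cL D^r\psi|\lesssim\sum_{l\ge3}\ \sum_{r_1+\dots+r_l=r+3-l}|D^{r_1}\psi|\cdots|D^{r_l}\psi| .
\end{equation}
We set $\nm{\psi}{\bH^k}^2:=\sum_{r\le k}\nm{D^r\psi}{L^2}^2$. For $k\ge1$, each of $\nm{\psi}{\bH^k}$ and $\nm{\nabla u}{H^k}$ is bounded by a polynomial in the other, by Kato's inequality and the embedding $H^1\subset L^p$, $2\le p<\infty$. For $k=1$ and $E(u)\le1$ the two norms are comparable.

The following proposition is essentially contained in \cite{DW}.

\begin{prop}\label{Ploc}
For $u_0\in\cE^\infty$ there is a unique maximal smooth solution, defined on an interval $[0,T_*)$. It stays in $\cE^\infty$, conserves the energy, and satisfies
\begin{equation}\label{en}
\frac{d}{dt}\nm{\psi}{\bH^k}^2\le C(k,E(u_0))\nm{\psi}{L^\infty}^2\nm{\psi}{\bH^k}^2\qquad(k\ge2).
\end{equation}
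If $T_*<\infty$, then $\int_0^{T_*}\nm{\psi}{L^\infty}^2dt=\infty$.
\end{prop}

We first record the equation for a difference, which is used again in Section \ref{S6}.

\begin{lem}\label{Ldiff}
Let $u,\tilde u$ be smooth solutions whose gradients are bounded by $\Lambda$ in $H^{15}$, and let $d:=\tilde u-u$. There is $c_\Lambda>0$ such that, as long as $\nm{d}{L^2}\le c_\Lambda$, the section $V:=\exp_u^{-1}\tilde u$ is defined, $|V|$ is comparable to $|d|$ with constants independent of $\Lambda$, and
\begin{equation}\label{lin}
\nm{\cL V-JR(V,\psi_k)\psi_k}{L^2}\le C_\Lambda\nm{d}{L^2}^{3/2}.
\end{equation}
\end{lem}

\begin{proof}
Interpolation between $L^2$ and $H^{16}$ gives $\nm{d}{H^4}\le C_\Lambda\nm{d}{L^2}^{3/4}$. Hence $d$ is uniformly small and $V$ is defined. For $0\le s\le1$ let $u^s:=\exp_u(sV)$ and $e(s):=\pa_tu^s-J\tau(u^s)$, viewed as a vector of the ambient space. Since $e(0)=e(1)=0$, we have $|e'(0)|\le\sup_s|e''(s)|$. Commuting derivatives as in (\ref{comp}) gives $e'(0)=\cL V-JR(V,\psi_k)\psi_k$. On the other hand,
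\[
|e''(s)|\le C_\Lambda(|V|+|\nabla V|+|\nabla^2V|+|\pa_tV|)^2\le C_\Lambda(|d|+|\nabla d|+|\nabla^2d|)^2,
\]
where we used the equation to estimate $\pa_td$. The $L^2$ norm of the last expression is at most $C_\Lambda\nm{d}{H^4}^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Ploc}]
\textit{Step 1}. We prove (\ref{en}). Integration by parts gives, for $0\le r\le s\le k$ (see \cite[Section 12]{H}),
\[
\nm{D^r\psi}{L^{2s/r}}\lesssim\nm{\psi}{L^\infty}^{1-r/s}\nm{D^s\psi}{L^2}^{r/s},
\qquad
\nm{D^s\psi}{L^2}\lesssim\nm{\psi}{L^2}^{1-s/k}\nm{\psi}{\bH^k}^{s/k}.
\]
Applying $W^{2,1}\subset L^\infty$ to $|\psi|^2$, we also get $\nm{\psi}{L^\infty}\lesssim\nm{\psi}{L^2}^{1-1/k}\nm{\psi}{\bH^k}^{1/k}$ for $k\ge2$. So for $r\le k$ the $L^2$ norm of a term in (\ref{high}) is at most
\[
C\nm{\psi}{L^\infty}^{l-1}\nm{D^{r+3-l}\psi}{L^2}\lesssim\nm{\psi}{L^\infty}^2\nm{\psi}{L^2}^{l-3}\nm{\psi}{\bH^k}.
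\]
Since $JD_kD_k$ is skew-symmetric and the energy is conserved, (\ref{en}) follows. The same proof works on the tori $(\R/2\ell\mathbb Z)\times\T$, uniformly in $\ell\ge1$.

\textit{Step 2}. On a closed surface, smooth data have a smooth solution whose existence time is bounded below in terms of the $H^3$ norm of the data \cite{DW} (see also \cite{D}). Since $\nabla u_0\to0$ at infinity, for large $\ell$ we can cut $u_0$ off to two constants in $\ell-2\le|x|\le\ell-1$, and join these constants by a curve in $N$. This gives data on $(\R/2\ell\mathbb Z)\times\T$ whose gradients are bounded in every $H^k$, uniformly in $\ell$. By (\ref{en}), the solutions obey uniform bounds on a time interval which depends only on a bound for $\nm{\nabla u_0}{H^2}$. A subsequence converges locally to a smooth solution on $Z$. The continuation criterion follows from this and (\ref{en}).

\textit{Step 3}. For two solutions with the same data, (\ref{lin}) gives $\frac d{dt}\nm{V}{L^2}^2\le C_\Lambda\nm{V}{L^2}^2$, so they coincide. In particular $u(t,x,y)=\iota(u(t,x,-y))$. In case (D), the boundary values are fixed points of $\iota$ which depend continuously on $t$. As $Q$ is an isolated fixed point, they equal $Q$. Hence $u(t)\in\cE^\infty$.
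\end{proof}

\section{Function spaces and the bilinear estimate}\label{S3}

In this section functions are defined on $[0,1]\times Z$ and are complex valued. The results apply to vector valued functions componentwise.

Let $V^2_\Delta$ be the space of right-continuous $f:[0,1]\to L^2(Z)$ with finite norm
\[
\nm{f}{V^2_\Delta}:=\sup_t\nm{f(t)}{L^2}+\sup_{t_0<\dots<t_M}\Big(\sum_{l}\nm{e^{-it_l\Delta}f(t_l)-e^{-it_{l-1}\Delta}f(t_{l-1})}{L^2}^2\Big)^{1/2}.
\]
Fix an even $\varphi\in C_c^\infty(-\frac14,\frac14)$ with $\varphi\ge0$ and $\sum_{l\in\mathbb Z}\varphi(\xi-l/4)=1$. For a bounded open interval $I$ with center $\xi_I$, let $P_I$ be the Fourier multiplier with symbol $\varphi((\xi-\xi_I)/|I|)$. This symbol is supported in the middle half of $I$. By a \textit{family} we mean a finite set of disjoint intervals.

For every family $\cF$ we have
\begin{equation}\label{str}
\nm{f}{L^4_{t,x,y}}+\nm{\sn f}{L^6_{t,x}}+\Big(\sum_{I\in\cF}\sup_t\nm{P_If(t)}{L^2}^4\Big)^{1/4}\lesssim\nm{f}{V^2_\Delta}.
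\end{equation}
Indeed, by the embedding $V^2_{rc}\subset U^4$ \cite[Corollary 2.6]{HHK}, it is enough to check this for the atoms $\sum_l1_{[t_{l-1},t_l)}e^{it\Delta}\phi_l$ with $\sum_l\nm{\phi_l}{L^2}^4=1$. The first bound then follows from the estimate $\nm{e^{it\Delta}\phi}{L^4([0,1]\times Z)}\lesssim\nm{\phi}{L^2}$ of \cite{TT}. The second follows from the one-dimensional $L^6$ Strichartz estimate and Minkowski's inequality, and the third from orthogonality.

Let $C_*\ge1$ be an absolute constant, to be fixed in Lemma \ref{L1}. An \textit{$I$-curve} is a Lipschitz function $\gamma:[0,1]\to\R$ with $|\gamma'-2\xi_I|\le C_*|I|$. Let $\cW_I$ be the set of Borel functions $w(t,x)$ such that
\[
0\le w\le|I|^2,\qquad \int_0^1w(t,\gamma(t))\,dt\le1\quad\text{for every $I$-curve }\gamma .
\]
We define
\[
Y_I(f):=\sup_{w\in\cW_I}\Big(\iint w\,\sn f^2\Big)^{1/2},\qquad
\nm{f}{S}:=\nm{f}{V^2_\Delta}+\sup_{\cF}\Big(\sum_{I\in\cF}Y_I(P_If)^2\Big)^{1/2}.
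\]
Both quantities are invariant under translations in $x$. Hence convolution with an integrable kernel is bounded for them, and in particular $Y_I(P_If)\lesssim Y_I(f)$. For $G\in L^1_tL^2$ we set
\[
\nm{G}{S'}:=\sup_{\nm vS\le1}\Big|\int_0^1\ip Gv\,dt\Big|,\qquad
\cR G(t):=\int_0^te^{i(t-s)\Delta}G(s)\,ds .
\]
By (\ref{str}), $\nm G{S'}\lesssim\nm{G}{L^{4/3}_{t,x,y}+L^1_tL^2}$. The two properties of $S$ which we need are the following.

\begin{prop}\label{Plin}
For $\phi\in L^2$ and $G\in L^1_tL^2$,
\[
\nm{e^{it\Delta}\phi+\cR G}{S}\lesssim\nm{\phi}{L^2}+\nm{G}{S'}.
\]
\end{prop}

\begin{prop}\label{Pbil}
For $f,g\in S$,
\[
\fB(f,g):=\nm{f(t,x,y)\overline{g(t,x,y')}}{L^2_{t,y,y'}\dot H^{1/2}_x}\lesssim\nm fS\nm gS .
\]
\end{prop}

We use the kernels $k_\alpha(x):=\pi^{-1}\alpha(1+\alpha^2x^2)^{-1}$. They have integral $1$, and $k_\alpha*k_\alpha=k_{\alpha/2}$ is comparable to $k_\alpha$. If the frequencies of $f$ lie in the concentric triple $3I$ and $\alpha=|I|$, then a reproducing kernel and the Cauchy-Schwarz inequality give
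\begin{equation}\label{bern}
\sn f^2+\alpha^{-2}\sn{(\pa_x-i\xi_I)f}^2\lesssim k_\alpha*\sn f^2 .
\end{equation}
The proof of Proposition \ref{Plin} starts with a smoothing estimate at one scale.

\begin{lem}\label{L1}
For each $w\in\cW_I$ there is a Lipschitz function $W(t,x)$ with $0\le W\le1$ such that
\begin{equation}\label{mor}
\iint\big(w+|I||\pa_xW|\big)\sn f^2\le C\Big(\nm{f(0)}{L^2}^2+2\re\int_0^1\ip{Lf}{Wf}\,dt\Big)
\end{equation}
for all $f\in C_tL^2$ with frequencies in $3I$ and $Lf\in L^1_tL^2$. The same holds for every translate in $x$ of the pair $(w,W)$.
\end{lem}

\begin{proof}
By a Galilean transformation we may assume $\xi_I=0$. Let $\alpha=|I|$ and $\tilde w:=k_\alpha*w$. Then $\tilde w\in\cW_I$ and $|\pa_x\tilde w|\le\alpha^3$. Define
\[
W_0(t,x):=\sup\Big\{\int_t^1\tilde w(s,\gamma(s))\,ds:\ \gamma\text{ is an $I$-curve},\ \gamma(t)=x\Big\},
\]
and $W:=k_\alpha*W_0$. The function $W_0$ is Lipschitz and takes values in $[0,1]$. Using curves which first move with the constant velocity $c=\pm C_*\alpha$, we get
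\[
W_0(t,x)\ge\int_0^h\tilde w(t+s,x+cs)\,ds+W_0(t+h,x+ch).
\]
Letting $h\to0$ gives, almost everywhere,
\begin{equation}\label{hj}
-\pa_tW_0\ge\tilde w+C_*\alpha|\pa_xW_0| .
\end{equation}
Now put $\rho:=k_\alpha*\sn f^2$ and $j:=2k_\alpha*\im\int_\T\bar f\pa_xf\,dy$. Then
\[
\pa_t\rho+\pa_xj=2k_\alpha*\re\int_\T\bar f\,Lf\,dy .
\]
By (\ref{bern}), $|j|\le C_0\alpha\rho$ with an absolute constant $C_0$. We fix $C_*:=C_0+1$. Multiplying the last identity by $W_0$, integrating and using (\ref{hj}), we obtain
\[
\iint(\tilde w+\alpha|\pa_xW_0|)\rho\le\nm{f(0)}{L^2}^2+2\re\int_0^1\ip{Lf}{Wf}\,dt .
\]
The left side controls that of (\ref{mor}), by (\ref{bern}) and $|\pa_xW|\le k_\alpha*|\pa_xW_0|$. The last assertion follows by translating $f$.
\end{proof}

The next lemma passes from many small intervals to one large interval.

\begin{lem}\label{L2}
Let $\cF$ be a family of intervals $I\subset3I'$ with $|I|\le|I'|$. Let $w_I\in\cW_I$, $\Theta_I\in L^2_{t,x,y}$ and $f_I:=\cR P_I(w_I^{1/2}\Theta_I)$. Then
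\[
Y_{I'}\Big(\sum_{I\in\cF}f_I\Big)^2\lesssim\sum_{I\in\cF}\nm{\Theta_I}{L^2}^2 .
\]
The same is true with $\cR$ replaced by its adjoint $\cR^*G(t)=\int_t^1e^{i(t-s)\Delta}G(s)\,ds$.
\end{lem}

\begin{proof}
Lemma \ref{L1} applied to $f_I$ gives $Y_I(f_I)^2\lesssim\nm{\Theta_I}{L^2}Y_I(f_I)$. Since $Y_I(f_I)$ is finite,
\begin{equation}\label{single}
Y_I(f_I)\lesssim\nm{\Theta_I}{L^2}.
\end{equation}
Let $f:=\sum_If_I$ and $\alpha:=|I'|$. Take $w\in\cW_{I'}$ with its function $W$, and set
\[
X:=\sup_{z\in\R}\iint(w+\alpha|\pa_xW|)(t,x+z)\,\sn f^2(t,x)<\infty .
\]
We estimate the right side of (\ref{mor}) for an arbitrary translate of $W$, still denoted by $W$. Fix $\chi\in C_c^\infty(-\frac14,\frac14)$ with $\chi(0)=1$. For $I\in\cF$ put $\beta:=|I|$ and $W^I:=\chi(-i\pa_x/\beta)W$.

Multiplication by $W^I$ moves frequencies by less than $\beta/4$. Since the intervals are disjoint, $P_I(W^If)=P_I(W^If_I)$. Moreover $|W^I|\lesssim1$, so (\ref{single}) gives
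\[
\Big|\int_0^1\ip{Lf_I}{W^If}\,dt\Big|\lesssim\nm{\Theta_I}{L^2}Y_I(f_I)\lesssim\nm{\Theta_I}{L^2}^2 .
\]
For the remainder we have $|W-W^I|\lesssim\min\{1,\beta^{-1}k_\beta*|\pa_xW|\}$. Therefore
\[
\beta^2\iint|W-W^I|^2\sn f^2\lesssim\beta\iint(k_\beta*|\pa_xW|)\sn f^2\le\frac\beta\alpha X .
\]
As $\nm{Lf_I}{L^2}\le\beta\nm{\Theta_I}{L^2}$, we conclude that
\[
X\lesssim\sum_I\nm{\Theta_I}{L^2}^2+X^{1/2}\sum_I\Big(\frac{|I|}{\alpha}\Big)^{1/2}\nm{\Theta_I}{L^2}.
\]
Since $\sum_I|I|\le3\alpha$, the Cauchy-Schwarz inequality gives the claim. The statement for $\cR^*$ follows by the symmetry $f(t)\mapsto\overline{f(1-t)}$, which replaces each interval $I$ by $-I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Plin}]
The second part of $\nm fS$ is the supremum of $\nm{\cT f}{\ell^2L^2}$ over the operators
\[
\cT f=(w_I^{1/2}P_If)_{I\in\cF},\qquad w_I\in\cW_I .
\]
Lemma \ref{L1} and orthogonality give
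\begin{equation}\label{free}
\nm{\cT e^{it\Delta}\phi}{\ell^2L^2}\lesssim\nm\phi{L^2},
\end{equation}
which proves the homogeneous estimate.

\textit{Step 1}. We claim that $\cT'\cR\cT^*$ is bounded on $\ell^2L^2$, uniformly over all pairs of such operators. Its matrix entry with index $(I',I)$ vanishes unless $I\cap I'\ne\emptyset$. Consider first the entries with $|I|\le|I'|$. Then $I\subset3I'$, and each $I$ meets at most two such $I'$. So this part is bounded by Lemma \ref{L2}. The adjoint of the part with $|I|>|I'|$ has the same form with $\cR^*$ in place of $\cR$, and is bounded for the same reason.

\textit{Step 2}. Let $v=\cR^*\cT^*\Theta$. The dual of (\ref{free}) gives
\[
\Big\|\int_a^be^{-is\Delta}\cT^*\Theta\,ds\Big\|_{L^2}\lesssim\nm{1_{[a,b]}\Theta}{\ell^2L^2},
\]
and hence $\nm v{V^2_\Delta}\lesssim\nm\Theta{\ell^2L^2}$. With Step 1 we get $\nm vS\lesssim\nm\Theta{\ell^2L^2}$. By duality, $\nm{\cT\cR G}{\ell^2L^2}\lesssim\nm G{S'}$.

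\textit{Step 3}. Let $v=\sum_l1_{[t_{l-1},t_l)}e^{it\Delta}\phi_l$ with $\sum_l\nm{\phi_l}{L^2}^2=1$. By (\ref{free}), $\nm vS\lesssim1$. Testing $G$ against these functions gives $\nm{\cR G}{V^2_\Delta}\lesssim\nm G{S'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pbil}]
We may assume that $\nm fS,\nm gS\le1$ and, by Fatou's lemma, that $f,g$ have bounded frequency support. Below, $h$ and $h'$ stand for either of $f,g$.

\textit{Step 1}. We dominate the localized norms by a measure. Let $\omega(\xi)$ be the supremum of
\[
\sum_{I\in\cF}\ \sum_{h=f,g}\Big(Y_I(P_Ih)^2+\sup_t\nm{P_Ih(t)}{L^2}^4\Big)
\]
over the families of intervals in $(-\infty,\xi)$. This function is nondecreasing, and bounded by (\ref{str}). Let $\nu$ be its Stieltjes measure, so that $\nu(\R)\lesssim1$. An interval $I=(a,b)$ can be added to any family in $(-\infty,a)$. Hence
\begin{equation}\label{nu}
Y_I(P_Ih)^2+\sup_t\nm{P_Ih(t)}{L^2}^4\le\omega(b)-\omega(a)\le\nu(\bar I).
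\end{equation}

\textit{Step 2}. Let $|I|=|I'|=\beta$ and $|\xi_I-\xi_{I'}|\ge(C_*+1)\beta$. Let $\Omega$ be the closed convex hull of $I\cup I'$. We claim that for every $z\in\R$,
\begin{equation}\label{pair}
\beta\iint\sn{P_Ih}^2(t,x)\,\sn{P_{I'}h'}^2(t,x+z)\lesssim c(I,I'):=\min\{\nu(\bar I),\nu(\bar I')\}\,\nu(\Omega)^{1/2}.
\end{equation}
Put $w(t,x):=\beta\sn{P_{I'}h'}^2(t,x+z)$. By (\ref{bern}) and (\ref{nu}), $w\lesssim\beta^2\nu(\bar I')^{1/2}$. Let $\gamma$ be an $I$-curve. For every $I'$-curve $\tilde\gamma$, the derivative of $\tilde\gamma-\gamma$ has a fixed sign and modulus at least $2\beta$. It follows that $\beta k_\beta(x-\gamma(t)-z)$ belongs to $\cW_{I'}$. So (\ref{bern}) gives
\[
\int_0^1w(t,\gamma(t))\,dt\lesssim Y_{I'}(P_{I'}h')^2\le\nu(\bar I')\lesssim\nu(\bar I')^{1/2}.
\]
Thus $w\in C\nu(\bar I')^{1/2}\cW_I$, and the left side of (\ref{pair}) is $O(\nu(\bar I)\nu(\bar I')^{1/2})$. The roles of $I$ and $I'$ can be exchanged, which proves (\ref{pair}).

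\textit{Step 3}. By Plancherel's theorem, $\fB(f,g)^2$ is a constant multiple of
\[
\int|p|\,\hat f(\xi_1,y)\,\overline{\hat g(\xi_2,y')}\,\hat g(\xi_3,y')\,\overline{\hat f(\xi_4,y)}\;d\xi_1\,dp\,dq\,dy\,dy'\,dt,
\]
where $\xi_2=\xi_1-p$, $\xi_3=\xi_1-p-q$ and $\xi_4=\xi_1-q$. Take a smooth partition of unity $\sum_{\alpha\in2^{\mathbb Z}}\zeta(p/\alpha,q/\alpha)=1$, with $\zeta$ supported in $1\le\max\{|p|,|q|\}\le4$. The Fourier transform of $|p|\zeta(p,q)$ is integrable. So $|p|\zeta(p/\alpha,q/\alpha)$ is a superposition, of total mass $O(\alpha)$, of characters $e^{i(sp+s'q)}$. These act on the four functions as translations in $x$.

In the term with index $\alpha$, decompose each function as $\sum_IP_I$ over the intervals of length $\beta:=\alpha/(10C_*)$ centered on $\frac\beta4\mathbb Z$. Call a pair of such intervals \textit{admissible} if $\alpha/2\le|\xi_I-\xi_{I'}|\le5\alpha$. A quadruple $(I_1,\dots,I_4)$ contributes only if its centers are within $O(\alpha)$ of one another. In addition, either $(I_1,I_2)$ and $(I_3,I_4)$ are admissible, or $(I_1,I_4)$ and $(I_2,I_3)$ are. We apply the Cauchy-Schwarz inequality in $y$ and $y'$, and then in $(t,x)$ to the two admissible pairs. Each pair occurs in $O(1)$ quadruples, so (\ref{pair}) yields
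\[
\fB(f,g)^2\lesssim\sum_\alpha\ \sum_{(I,I')\text{ admissible}}c(I,I').
\]

\textit{Step 4}. For an admissible pair let $\Omega^*:=\{(\xi,\eta)\in\Omega^2:|\xi-\eta|\ge\alpha/5\}$. Every $\eta\in\Omega$ is at distance at least $\alpha/5$ from $I$ or from $I'$. Therefore $\min\{\nu(\bar I),\nu(\bar I')\}\nu(\Omega)\le(\nu\times\nu)(\Omega^*)$, and
\[
c(I,I')\le\int_{\Omega^*}\nu([\xi,\eta])^{-1/2}\,d\nu(\xi)\,d\nu(\eta),
\]
where $[\xi,\eta]$ is the closed interval between $\xi$ and $\eta$. On $\Omega^*$, $|\xi-\eta|$ is comparable to $\alpha$, so the sets $\Omega^*$ have bounded overlap. For fixed $\xi$ we have $\nu\{\eta:\nu([\xi,\eta])\le s\}\le2s$. Hence $\int\nu([\xi,\eta])^{-1/2}d\nu(\eta)\lesssim\nu(\R)^{1/2}$, and $\fB(f,g)^2\lesssim\nu(\R)^{3/2}\lesssim1$.
\end{proof}

\section{Orthonormal frames and the modified equation}\label{S4}

Throughout this section, $u(t)\in\cE^\infty$ is a smooth solution on $[0,T]$. A unitary frame of $u^*TN$ identifies sections with $\C^n$-valued functions and $J$ with $i$. It gives $D_\alpha=\pa_\alpha+A_\alpha$ with skew-Hermitian matrices $A_\alpha$, and (\ref{comp}) becomes
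\begin{equation}\label{curv}
\pa_\alpha A_\beta-\pa_\beta A_\alpha+[A_\alpha,A_\beta]=R(\psi_\alpha,\psi_\beta).
\end{equation}
Let $K$ be the convolution in $y$ with the kernel $K(y)=(\pi-y)/2\pi$, $0<y<2\pi$. This kernel is bounded, and $K\pa_yh=h-\av h$. We set
\[
m(t,x):=\sn\psi^2,\qquad \mu(t,x):=\int_\T|\psi|^2\,\cM(|\psi|+m)\,dy\ \ge\ \int_\T|\psi|^3dy+m^2 .
\]

\begin{lem}\label{Lframe}
There is a unitary frame on $[0,T]\times Z$ such that
\[
A_2=0,\qquad \av A_1=0,\qquad \lim_{x\to-\infty}\av A_0=0 .
\]
In this frame $A_0$, $A_1$ and $\pa_xA_1$ are bounded, and
\begin{gather}
A_1=KR(\psi_2,\psi_1),\qquad A_0-\av A_0=KR(\psi_2,\psi_0),\label{A}\\
\pa_x\av A_0=\av\big(R(\psi_1,\psi_0)-[A_1,A_0-\av A_0]\big).\label{A0}
\end{gather}
\end{lem}

\begin{proof}
\textit{Step 1}. Each loop $y\mapsto u(t,x,y)$ has trivial holonomy. In case (N), the loop retraces itself by (\ref{sym}). In case (D), the arc from $y=0$ to $y=\pi$ is a loop at $Q$; let $P$ be its parallel transport. The arc from $0$ to $-\pi$ is its image under $\iota$, and has the same parallel transport $d\iota_QP\,d\iota_Q^{-1}=P$. So in both cases a smooth unitary frame on $\{y=0\}$ extends by parallel transport in $y$ to a smooth periodic frame, for which $A_2=0$.

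\textit{Step 2}. We change the frame by a unitary matrix $g(t,x)$ with $\pa_xg=-(\av A_1)g$. This preserves $A_2=0$ and gives $\av A_1=0$. Now (\ref{A}) and (\ref{A0}) follow from (\ref{curv}). By (\ref{A}), the matrices $A_1$, $\pa_xA_1$ and $A_0-\av A_0$ are bounded, and the right side of (\ref{A0}) belongs to $C_tL^1_x$. Thus $\av A_0$ has a limit as $x\to-\infty$, which is continuous in $t$. A last change of frame, depending only on $t$, makes this limit zero.
\end{proof}

\begin{rmk}
The symmetry (\ref{sym}) enters the a priori estimate only through Step 1. For a general map on $Z$, the mean of $A_2$ cannot be removed. It acts on the mode $e^{ily}$ as a potential of size $|l|$, which can confine waves in $x$, so we do not expect an $L^4$ estimate without loss. Our method leaves open the problem on the cylinder without symmetry.
\end{rmk}

In the frame of Lemma \ref{Lframe} we have $\cL=L-\cP$, where
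\[
\cP f=-A_0f+2iA_1\pa_xf+i(\pa_xA_1)f+iA_1^2f .
\]
The tensor $R$ is antisymmetric and satisfies $R(iX,iY)=R(X,Y)$. Hence
\begin{equation}\label{Rab}
R(X,Y)=R_{ab}\,(X^a\bar Y^b-Y^a\bar X^b)
\end{equation}
with matrices $R_{ab}(t,x,y)$, where $a,b$ are summed from $1$ to $n$. Since $N$ is compact and $|A_1|\lesssim m$ by (\ref{A}),
\begin{equation}\label{Rb}
|R_{ab}|\lesssim1,\qquad|\pa_xR_{ab}|\lesssim|\psi|+m .
\end{equation}
The form $\sigma(X,Y):=R(X,iY)$ is symmetric. We put
\[
s_{jk}:=\sigma(\psi_j,\psi_k)-\tfrac12\delta_{jk}\big(\sigma(\psi_1,\psi_1)+\sigma(\psi_2,\psi_2)\big),\qquad B:=Ks_{21}.
\]

\begin{prop}\label{Pstr}
We have $\cP f=\mathcal Cf+Uf-Ff$, with the following properties.\\
(i) Omitting the variables $(t,x)$,
\[
\begin{aligned}
\mathcal Cf(y)=2i\int_\T K(y-y')R_{ab}(y')\Big[&\psi_2^a(y')\,\pa_x\big(\bar\psi_1^b(y')f(y)\big)\\
&-\psi_1^a(y')\,\pa_x\big(\bar\psi_2^b(y')f(y)\big)\Big]dy'.
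\end{aligned}
\]
(ii) The matrix $U$ satisfies $|U|\lesssim|\psi|^2+m+\mu$.\\
(iii) The matrix $F:=\av(A_0-s_{11})$ tends to $0$ as $x\to-\infty$, and
\[
\pa_xF=-\av[A_1,\pa_xB]+O\big((1+m)\mu\big).
\]
\end{prop}

\begin{proof}
A spatial covariant derivative falling on $R$ produces a factor $O(|\psi|)$. We start from $R(\psi_2,\psi_0)=\sigma(\psi_2,D_1\psi_1)+\sigma(\psi_2,D_2\psi_2)$ and add
\[
0=\sigma(\psi_1,D_2\psi_1)-\sigma(\psi_1,D_1\psi_2).
\]
By the symmetry of $\sigma$, this gives
\[
R(\psi_2,\psi_0)=\sigma(\psi_2,\pa_x\psi_1)-\sigma(\psi_1,\pa_x\psi_2)+\tfrac12\pa_y\sigma(\psi_k,\psi_k)+O(|\psi|^3+m|\psi|^2).
\]
By (\ref{Rab}), $\sigma(X,Y)=-iR_{ab}(X^a\bar Y^b+Y^a\bar X^b)$. Write $\equiv$ for equality up to terms which obey the bound in (ii). Then (\ref{A}) and (\ref{Rb}) give
\[
\begin{aligned}
-A_0+F&\equiv iK\big[R_{ab}(\psi_2^a\pa_x\bar\psi_1^b+\pa_x\psi_1^a\,\bar\psi_2^b-\psi_1^a\pa_x\bar\psi_2^b-\pa_x\psi_2^a\,\bar\psi_1^b)\big],\\
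i\pa_xA_1&\equiv iK\big[R_{ab}(\psi_2^a\pa_x\bar\psi_1^b-\pa_x\psi_1^a\,\bar\psi_2^b-\psi_1^a\pa_x\bar\psi_2^b+\pa_x\psi_2^a\,\bar\psi_1^b)\big],\\
2iA_1&=2iK\big[R_{ab}(\psi_2^a\bar\psi_1^b-\psi_1^a\bar\psi_2^b)\big],
\end{aligned}
\]
and $A_1^2\equiv0$. In the sum of the first two lines, the terms in which $\pa_x$ falls on an unconjugated factor cancel. This proves (i) and (ii).

For (iii), the identity $D_k\psi_j=D_j\psi_k$ gives
\[
R(\psi_j,\psi_0)=D_ks_{jk}+O(|\psi|^3)=\pa_xs_{j1}+\pa_ys_{j2}+O(|\psi|^3+m|\psi|^2).
\]
Hence $\av R(\psi_1,\psi_0)=\pa_x\av s_{11}+O(\mu)$ and $A_0-\av A_0\equiv\pa_xB$. We insert these relations in (\ref{A0}) and use $|A_1|\lesssim m$.
\end{proof}

\section{A priori estimate}\label{S5}

We come to the main estimate, from which Theorem \ref{T1} will follow.

\begin{prop}\label{Pkey}
There is $\ep_1>0$ with the following property. Let $T\le1$, and let $u(t)\in\cE^\infty$ be a smooth solution on $[0,T]$ with $\ep:=\nm{\nabla u_0}{L^2}\le\ep_1$. Then, with norms taken on $[0,T]\times Z$, we have $\nm\psi{L^4}\lesssim\ep$ and
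\begin{equation}\label{key}
\nm{f}{L^\infty_tL^2}+\nm f{L^4}\lesssim\nm{f(0)}{L^2}+\nm{\cL f}{L^{4/3}+L^1_tL^2}
\end{equation}
for every smooth section $f$ of $u^*TN$ with $f,Df,D^2f,D_0f\in L^\infty_tL^2$.
\end{prop}

Let us derive the theorem before proving the proposition.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\ep=\nm{\nabla u_0}{L^2}\le\ep_1$, $T\le1$ and $T<T_*$. By (\ref{high}), $|\cL D\psi|\lesssim|\psi|^2(|D\psi|+|\psi|^2)$. At each time, the Gagliardo-Nirenberg inequality and Kato's inequality give
\[
\nm\psi{L^8(Z)}^2\lesssim\ep\big(\nm\psi{L^4(Z)}+\nm{D\psi}{L^4(Z)}\big).
\]
So (\ref{key}), applied to the components of $D\psi$, yields
\[
\nm{D\psi}{L^\infty_tL^2}+\nm{D\psi}{L^4}\lesssim\nm{D\psi(0)}{L^2}+\ep^2\big(\nm{D\psi}{L^4}+\ep\big).
\]
After decreasing $\ep_1$ we can absorb the term $\ep^2\nm{D\psi}{L^4}$. Since $W^{1,4}(Z)\subset L^\infty$, we obtain
\[
\nm\psi{L^\infty_t\bH^1}+\nm\psi{L^4_tL^\infty}\lesssim\nm{\psi(0)}{\bH^1}.
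\]
The energy is conserved, so this argument can be repeated on consecutive unit intervals. Thus $\int\nm\psi{L^\infty}^2dt$ is finite on every bounded subinterval of $[0,T_*)$, and Proposition \ref{Ploc} gives $T_*=\infty$. The bounds in (ii) follow as well. For later use, we note that (\ref{en}) now gives
\begin{equation}\label{Hk}
\sup_{0\le s\le t}\nm{\nabla u(s)}{H^k}\le C\big(k,t,\nm{\nabla u_0}{H^k}\big)\qquad(k\ge1)
\end{equation}
whenever $\nm{\nabla u_0}{L^2}\le\ep_1$, with $C$ nondecreasing in its last argument.
\end{proof}

Proposition \ref{Pkey} is a consequence of the following bound for $\cP$. We work in the frame of Lemma \ref{Lframe}.

\begin{lem}\label{Lcub}
Suppose that $\psi$ has an extension from $[0,T]$ to $[0,1]$ with $S$ norm $\delta\le1$. If $f\in S\cap L^\infty([0,T];H^1)$, then
\[
\nm{1_{[0,T]}\cP f}{S'}\lesssim\delta^2\nm fS .
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{Pkey}]
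By Lemma \ref{Lframe}, $L\psi$ and $Lf$ belong to $L^\infty_tL^2$. The function $\theta(T'):=\nm{1_{[0,T']}L\psi}{S'}$ is therefore continuous on $[0,T]$, and $\theta(0)=0$. The function
\[
e^{it\Delta}\psi(0)+\cR(1_{[0,T']}L\psi)
\]
extends $\psi$ from $[0,T']$, and its $S$ norm is $O(\ep+\theta(T'))$ by Proposition \ref{Plin}. By (\ref{msm}), $L\psi=\cP\psi+O(|\psi|^3)$. So if $\theta(T')\le\ep$, then Lemma \ref{Lcub} and (\ref{str}) give $\theta(T')\lesssim\ep^3$. For small $\ep_1$, continuity shows that $\theta(T)\le\ep$. Hence $\psi$ has an extension with $\delta\lesssim\ep$, and $\nm\psi{L^4}\lesssim\ep$.

Extend $f$ in the same way. The extension has finite $S$ norm, and
\[
\nm fS\lesssim\nm{f(0)}{L^2}+\ep^2\nm fS+\nm{1_{[0,T]}\cL f}{S'} .
\]
Absorbing the middle term and using (\ref{str}), we get (\ref{key}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lcub}]
Let $\nm fS,\nm vS\le1$. We estimate $\int_0^T\ip{\cP f}v\,dt$ by Proposition \ref{Pstr}. All time integrals below are over $[0,T]$.

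\textit{Step 1}. We collect some bounds. By (\ref{str}), $\nm m{L^2}+\nm m{L^3}\lesssim\delta^2$. Moreover
\[
\mu\le\sn\psi\,\nm\psi{L^4_y}\nm{\cM|\psi|}{L^4_y}+m\,\cM m,
\]
and $\sn\psi$ has norm $O(\delta)$ in $L^2_{t,x}\cap L^6_{t,x}$. H\"older's inequality and the maximal theorem give
\begin{equation}\label{mu}
\nm\mu{L^1_{t,x}}+\nm\mu{L^{3/2}_{t,x}}\lesssim\delta^3 .
\end{equation}
Thus $U$ is the sum of a term of size $O(\delta^2)$ in $L^2_{t,x,y}$ and a term bounded by $C\mu$. By (\ref{str}), the contribution of $Uf$ is $O(\delta^2)$.

We also need a multiplier estimate. If $\kappa$ is bounded and locally absolutely continuous on $\R$, then $|\kappa(x)-\kappa(x')|\lesssim\min\{\nm\kappa{L^\infty},|x-x'|\cM(\pa_x\kappa)(x)\}$. Hence
\begin{equation}\label{kap}
\int_\R\frac{|\kappa(x)-\kappa(x')|^2}{|x-x'|^2}\,dx'\lesssim\nm\kappa{L^\infty}\cM(\pa_x\kappa)(x).
\end{equation}
Writing the $\dot H^{1/2}$ norm in terms of differences, we deduce
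\begin{equation}\label{mult}
\nm{\kappa\Gamma}{\dot H^{1/2}}^2\lesssim\nm\kappa{L^\infty}^2\nm\Gamma{\dot H^{1/2}}^2+\nm\kappa{L^\infty}\int_\R|\Gamma|^2\cM(\pa_x\kappa)\,dx .
\end{equation}

\textit{Step 2}. The contribution of $\mathcal Cf$ is a finite sum of integrals
\[
\int\kappa\,\psi(y')\overline{v(y)}\;\pa_x\big(\overline{\psi(y')}f(y)\big)\,dx\,dy\,dy'\,dt .
\]
Here $\psi$, $f$ and $v$ stand for scalar components, and by (\ref{Rb}) we have $|\kappa|\lesssim1$ and $|\pa_x\kappa|\lesssim|\psi(y')|+m$. We use $|\int g\,\pa_xh\,dx|\lesssim\nm g{\dot H^{1/2}}\nm h{\dot H^{1/2}}$ and then (\ref{mult}). Each integral is bounded by a constant times
\[
\Big(\fB(\psi,v)^2+\iint\mu\,\sn v^2\Big)^{1/2}\fB(f,\psi).
\]
This is $O(\delta^2)$ by Proposition \ref{Pbil}, (\ref{mu}) and (\ref{str}).

\textit{Step 3}. We claim that
\begin{equation}\label{dens}
\nm{A_1}{L^2_{t,y}\dot H^{1/2}}+\nm B{L^2_{t,y}\dot H^{1/2}}\lesssim\delta^2 .
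\end{equation}
For $g,h\in L^2(\T;\C^{2n})$ we have
\begin{equation}\label{rank}
\int_\T|g\otimes\bar g-h\otimes\bar h|(y)\,dy\lesssim\nm{g(y)\otimes\bar g(y')-h(y)\otimes\bar h(y')}{L^2_{y,y'}} .
\end{equation}
Indeed, both sides are unchanged if $h$ is multiplied by a constant phase, so we may assume that the inner product $(g,h)$ is nonnegative. The left side is at most $\|g-h\|(\|g\|+\|h\|)$. The square of the right side is
\[
\|g\|^4+\|h\|^4-2(g,h)^2\ge\tfrac12\|g-h\|^2\|g+h\|^2\ge\tfrac12\|g-h\|^2(\|g\|^2+\|h\|^2).
\]
This proves (\ref{rank}).

Each entry of $A_1$ or $B$ is a sum of terms $b=K(\kappa\Gamma)$, where $\Gamma$ is an entry of $\psi\otimes\bar\psi$ and $\kappa$ obeys the bounds (\ref{Rb}). For such a term,
\[
\begin{aligned}
|b(x,y)-b(x',y)|^2\lesssim{}&\Big(\int_\T|\Gamma(x,y')-\Gamma(x',y')|\,dy'\Big)^2\\
&+m(x)\int_\T|\kappa(x,y')-\kappa(x',y')|^2|\psi(x,y')|^2dy'.
\end{aligned}
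\]
We divide by $|x-x'|^2$ and integrate. By (\ref{rank}) and (\ref{kap}), the result is at most a constant times $\fB(\psi,\psi)^2+\iint m\mu\lesssim\delta^4$. This is (\ref{dens}).

\textit{Step 4}. It remains to treat $Ff$. For components of $f$ and $v$, put
\[
\Phi(t,x):=\int_x^\infty\!\!\int_\T f\bar v\,dy\,dx',\qquad\text{so that}\quad|\Phi|\le1,\quad|\pa_x\Phi|\le\sn f\sn v .
\]
Since $F$ is independent of $y$ and vanishes at $x=-\infty$, its contribution is a sum of entries of matrices $\iint\Phi\,\pa_xF$. The error term in Proposition \ref{Pstr} (iii) is $O(\delta^3)$ in $L^1_{t,x}$, by (\ref{mu}). The commutator term is bounded by a constant times
\[
\nm{\Phi A_1}{L^2_{t,y}\dot H^{1/2}}\nm B{L^2_{t,y}\dot H^{1/2}} .
\]
By (\ref{mult}), (\ref{dens}) and (\ref{str}),
\[
\nm{\Phi A_1}{L^2_{t,y}\dot H^{1/2}}^2\lesssim\delta^4+\iint m^2\,\cM(\sn f\sn v)\lesssim\delta^4 .
\]
So the commutator term is $O(\delta^4)$, and the lemma is proved.
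\end{proof}

\section{Continuity}\label{S6}

We finally prove Theorem \ref{T2}. The constant $\ep_0$ is chosen much smaller than $\ep_1$. We begin with two smooth solutions which are very close to each other.

\begin{prop}\label{Pnear}
Let $u(t),\tilde u(t)\in\cE^\infty$ be smooth solutions on $[0,1]$ whose gradients are bounded by $\ep_1$ in $L^2$ and by $\Lambda$ in $H^{15}$. There is $\eta=\eta(\Lambda)>0$ such that, if $\nm{u_0-\tilde u_0}{L^2}\le\eta$, then
\[
\nm{u-\tilde u}{L^\infty_tL^2}\le C\nm{u_0-\tilde u_0}{L^2},
\]
where $C$ does not depend on $\Lambda$.
\end{prop}

\begin{proof}
Consider an interval $[0,T]$ on which $\nm{u-\tilde u}{L^2}\le\eta^{1/2}$. Lemma \ref{Ldiff} and Proposition \ref{Pkey} give
\[
\nm V{L^\infty_tL^2}+\nm V{L^4}\lesssim\nm{V(0)}{L^2}+\ep_1^2\nm V{L^4}+C_\Lambda\eta^{1/4}\nm V{L^\infty_tL^2}.
\]
If $\ep_1$ and $\eta$ are small, the last two terms are absorbed. Then $\nm{u-\tilde u}{L^2}\le C\nm{u_0-\tilde u_0}{L^2}<\eta^{1/2}$ on $[0,T]$, and by continuity we may take $T=1$.
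\end{proof}

To remove the dependence on $\Lambda$, we join the data by a short path. Let $\chi_h$, $0<h\le1$, be a radial mollifier on $Z$ supported in a ball of radius $h$, and let $\Pi$ be the nearest point projection onto $N$. Let $u_0\in\mathcal B$. By the Poincar\'e inequality, $\chi_h*u_0$ stays within $C\ep_0$ of $N$ (see \cite{SU}). So we may define
\[
u_0^h:=\Pi(\chi_h*u_0),\qquad u_0^0:=u_0 .
\]
These maps satisfy (\ref{sym}), because $\iota$ is orthogonal. In case (D), the Poincar\'e inequality also shows that their boundary values lie within $C\ep_0$ of $Q$. Being fixed points of $\iota$, these values equal $Q$. Thus $u_0^h\in\cE^\infty$ for $h>0$, and
\begin{equation}\label{moll}
\nm{\nabla u_0^h}{L^2}+\nm{\pa_hu_0^h}{L^2}\lesssim\ep_0,\qquad u_0^h\to u_0\ \text{ in }\cE^1\ \text{ as }h\to0 .
\end{equation}
If $u_0\in\cE^k$, then $\nabla u_0^h$ is bounded in $H^{k-1}$ uniformly in $h$.

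\begin{proof}[Proof of Theorem \ref{T2}]
\textit{Step 1}. We prove (\ref{lip}) for $u_0,\tilde u_0\in\mathcal B\cap\cE^\infty$. Let $d:=\nm{u_0-\tilde u_0}{L^2}\in(0,\ep_0)$ and $h_0:=d/\ep_0$. Then
\[
\nm{\chi_{h_0}*(u_0-\tilde u_0)}{L^\infty}\lesssim d/h_0=\ep_0 .
\]
We go from $u_0$ to $u_0^{h_0}$ through the maps $u_0^h$, then to $\tilde u_0^{h_0}$ through the maps
\[
\Pi\big(\chi_{h_0}*((1-s)u_0+s\tilde u_0)\big),\qquad0\le s\le1,
\]
and then to $\tilde u_0$ through the maps $\tilde u_0^h$. As above, this path lies in $\cE^\infty$. It is continuous in $L^2$ and has length $O(h_0\ep_0+d)=O(d)$. Along it, the gradient is at most $C\ep_0\le\ep_1$ in $L^2$, and is bounded in $H^{15}$.

Fix an integer $M\ge1$. By (\ref{Hk}), the solutions with these data have gradients bounded in $H^{15}$ on $[0,M]$ by some $\Lambda$. For a sufficiently fine partition of the path, we can apply Proposition \ref{Pnear} $M$ times to each pair of consecutive data. Summing over the partition gives $\nm{u(t)-\tilde u(t)}{L^2}\le C^{M+1}d$ on $[0,M]$, which is (\ref{lip}).

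\textit{Step 2}. Let $u_0\in\mathcal B$. For small $h$ we have $u_0^h\in\mathcal B$ by (\ref{moll}). By Step 1, the corresponding solutions $u^h$ converge in the $L^2$ distance, locally uniformly in $t$. Denote the limit by $\Psi_tu_0$. Lower semicontinuity gives $\Psi_tu_0\in\mathcal B$ and $E(\Psi_tu_0)\le E(u_0)$. The estimate (\ref{lip}) passes to the limit, which proves (b), and so does the identity $\Psi_s\Psi_t=\Psi_{s+t}$. Applying the energy inequality to $\Psi_{-t}$, we get $E(\Psi_tu_0)=E(u_0)$. Assertion (c) follows from (\ref{Hk}) applied to $u^h$.

\textit{Step 3}. Let $t_j\to t$ and $u_{0,j}\to u_0$ in $\mathcal B$. By (b), $\Psi_{t_j}u_{0,j}-\Psi_tu_0\to0$ in $L^2$. So the gradients converge weakly in $L^2$. Their norms converge by the conservation of energy, and hence they converge strongly. This proves the continuity in (a). The extension is unique because $\mathcal B\cap\cE^\infty$ is dense in $\mathcal B$.

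Finally, regard $J(u)$ as a matrix which vanishes on the normal space of $N$. Then (\ref{sm}) reads
\[
\pa_tu=\sum_{k=1}^2\Big(\pa_k\big(J(u)\pa_ku\big)-\pa_k\big(J(u)\big)\,\pa_ku\Big)\quad\text{on }\R\times Z .
\]
This identity, in the sense of distributions, is stable under locally uniform convergence in $\cE^1$. Therefore $\Psi_tu_0$ is a weak solution.
\end{proof}

\end{document}
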